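\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}
\newtheorem{rem}{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}
\title{Long MDS Codes Lie on Curves,\\ and a Bound for Hermitian Quantum MDS Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Most known quantum MDS codes come from Hermitian self-orthogonal MDS codes over $\F_{q^2}$. For generalized Reed--Solomon codes the resulting distance is at most $q+1$, but for general codes the known upper bounds are of order $q^2$. We show that there is an absolute constant $\delta_0>0$ such that every quantum MDS code of this kind with length at least $q^{2-2\delta_0}$ has distance at most $q^{1+o(1)}$. In particular, Hermitian self-dual MDS codes have length less than $q^{2-2\delta_0}$ for large $q$. These bounds follow from a structure theorem for classical codes: in every $[n,k]$ MDS code over $\F_Q$ with $n\ge Q^{1-\delta_0}$ and $Q^{1/4}\le k\le n/2$, all but $Q^{o(1)}$ columns lie on an irreducible curve of degree $k+Q^{o(1)}$. Thus every such code is essentially an algebraic geometry code. The main step is to count the solutions of a system of bilinear equations on two arcs.
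\end{abstract}

\section{Introduction}
A $q$-ary quantum code of length $n$ and minimum distance $k+1$ encodes at most $n-2k$ qudits. Codes that attain this bound are the quantum MDS codes $[[n,n-2k,k+1]]_q$. Their standard source is the \emph{Hermitian construction}, which turns a Hermitian self-orthogonal $[n,k]$ MDS code over $\F_{q^2}$ into such a quantum code \cite{AK,KKKS}.

Jin and Xing \cite{JX} applied this construction to generalized Reed--Solomon (GRS) codes and obtained length $q^2+1$ with every distance up to $q+1$ other than $q$. They identified large distance as the main difficulty, and many later constructions pursue the same goal (see the references in \cite{BV}). This leaves a basic question: how large a distance can the Hermitian construction give if \emph{all} MDS codes are allowed? An answer requires some knowledge of MDS codes far below the maximal length. We provide such knowledge for lengths down to a fixed power of the field size.

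\subsection*{Main result and comparison with previous results}
The following was known.
\begin{itemize}
\item[(i)] Hermitian self-orthogonal GRS codes have $k\le q$ \cite{Ball}. A few sporadic non-GRS codes have $k>q$ (see \cite{McG}), and Hermitian self-dual MDS codes of length $2q$ exist for odd $q$ \cite{HZ}.
\item[(ii)] Stabilizers that are only $\F_p$-linear, where $q=p^h$, reach distance $(q^2-1)/(p+1)+2$ \cite{McG}.
\item[(iii)] Every quantum MDS code with $k\ge2$ has $n\le q^2+k-1$ \cite{HG}. The linear MDS conjecture, proved in \cite{CHWZ}, gives $2k\le n\le q^2+2$ for the Hermitian construction.
\item[(iv)] Linear MDS codes of length $Q+1$ over $\F_Q$ have recently been classified in wide ranges \cite{odd,even}. The structure theorems known to us either need length greater than $Q/2$ (see \cite{BL}), or assume algebraic structure in advance, such as a small Schur square \cite{Schur}.
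\end{itemize}
Our main result is as follows.

\begin{thm}[Main Theorem]\label{thm:main}
There is an absolute constant $\delta_0>0$ such that, for every $\epsilon>0$, the following hold for all sufficiently large prime powers $Q$ and $q$.
\begin{itemize}
\item[{\rm(i)}] Let $C$ be a linear $[n,k]$ MDS code over $\F_Q$ with $n\ge Q^{1-\delta_0}$ and $Q^{1/4}\le k\le n/2$. Then all but at most $Q^\epsilon$ columns of a generator matrix lie on one absolutely irreducible curve in $\PP^{k-1}$, defined over $\F_Q$, of degree at most $k+Q^\epsilon$.
\item[{\rm(ii)}] A Hermitian self-orthogonal $[n,k]$ MDS code over $\F_{q^2}$ with $n\ge q^{2-2\delta_0}$ has $k\le q^{1+\epsilon}$.
\item[{\rm(iii)}] Every Hermitian self-orthogonal MDS code over $\F_{q^2}$ has dimension less than $q^{2-2\delta_0}$, and every Hermitian self-dual one has length less than $q^{2-2\delta_0}$.
\end{itemize}
\end{thm}
\begin{proof}
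Part (i) is Theorem \ref{thm:curve} and part (ii) is Theorem \ref{thm:herm}. Part (iii) follows from (ii) with $\epsilon=1/2$, since $k\le n/2$.
\end{proof}

\begin{rem}{\rm
Let $\Delta=Q^\epsilon$. By Clifford's theorem and Riemann--Roch, the curve in (i) has genus at most $\Delta+1$. After $2\Delta+1$ coordinates are deleted, $C$ is a subcode of codimension at most $\Delta+1$ of an algebraic geometry code on it. Codes of rate above $1/2$ are covered through their duals.
}\end{rem}

\subsection*{Our techniques}
Shorten $C$ to a large constant dimension $j$, and shorten its dual as well. Orthogonality then gives many solutions of $\sum_i u_i\otimes v_i=0$, with the $u_i$ on one arc and the $v_i$ on another. The container theorem for arcs \cite{CNYZ,BMS} confines the $v_i$ to a few small sets. We prove that so many solutions can exist only if the matrices $u_i\otimes v_i$ are usually far from independent. This step combines a count of closed walks, entropy, and the polynomial method from the joints problem \cite{GK,KSS,Qu}. The extra dependencies give functions that multiply large subcodes of $C$ into $C$, and these functions define the curve. Finally, a function of small degree on the curve is incompatible with Hermitian self-orthogonality when $k$ is much larger than $q$.

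\subsection*{Organization of the paper}
Section 2 bounds the number of solutions of the bilinear system. Section 3 derives the structure theorem. Section 4 applies it to quantum codes.

\section{A system of bilinear equations}
Write $\F=\F_Q$. Logarithms and entropies are to base $Q$. We choose constants $\lambda,\delta,\beta,1/j,1/Q$ in this order, each sufficiently small in terms of the preceding ones, with $1/\lambda$ an integer. Thus $\lambda$ and $\delta$ are absolute, and $\beta$ may be as small as we like. Let $w$ be the multiple of $1/\lambda$ nearest to $Q^\beta$, and put $d=\lambda w$. Constants in $O(\cdot)$ are absolute. The symbol $o(1)$ denotes a quantity bounded by $C(\lambda)(\delta+\beta+1/j)$ plus a term tending to $0$ as $Q\to\infty$. It can be made smaller than any prescribed function of $\lambda$. For example, $w!=Q^{o(w)}$.

An \emph{arc} in $\PP^{j-1}(\F)$ is a set of points any $j$ or fewer of which are independent. Call $X\subseteq\PP^{j-1}(\F)$ \emph{thin} if $|X|\le Q^{1+\delta}$ and $X$ is a union of at most $Q^{3\delta}$ arcs.

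\begin{lem}\label{lem:cont}
There is a family of $Q^{o(w)}$ thin sets such that every arc has fewer than $Q^{1-2\delta}$ points outside some member.
\end{lem}
\begin{proof}
We use two known results. By \cite[Theorem 1.1]{CNYZ}, there is $c=c(j)$ such that every set of $v\ge cQ$ points in $\F^{j-1}$ carries a hypergraph of $e\ge v^j/(cQ)$ affinely dependent $j$-sets, in which each $i$-set lies in at most $c\,v^{j-i}Q^{-(j-i)/(j-1)}$ edges ($1\le i\le j$). This number is at most $c^2\tau^{i-1}e/v$, where $\tau=Q^{1/(j-1)}/v$. By \cite[Proposition 3.1]{BMS}, under this condition each independent set lies in $S\cup f(S)$ for one of its subsets $S$ with $|S|\le j\tau v$. Here $f(S)$ depends only on $S$ and has at most $(1-\gamma)v$ points, with $\gamma=\gamma(j)>0$.

Iterate this $O_j(\ln Q)$ times in each of the $j$ affine charts. We get $\exp(O_j(Q^{1/(j-1)}\ln^2Q))=Q^{o(w)}$ sets of size $O_j(Q)$ such that every arc lies in one of them. From each set, remove arcs of size at least $Q^{1-2\delta}$ as long as possible. The union of the removed arcs is the required thin set.
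\end{proof}

The next lemma is the standard polynomial argument for joints \cite{KSS,Qu}.

\begin{lem}\label{lem:joints}
Let $A$ be a finite subset of an $\F$-vector space, and let $\binom{R+D}{R}>|A|$. There are subspaces $E(y)$, $y\in A$, of dimension less than $R$ with the following property. If $y\in A$ is random, $\ell$ is a random affine line through $y$, and $\pi$ is the probability that the direction of $\ell$ lies in $E(y)$, then
\[H(y\mid\ell)\le\pi+(1-\pi)\log D+o(1).\]
\end{lem}
\begin{proof}
Let $\emptyset\ne A'\subseteq A$. For $y\in A'$ consider the span of the directions of the lines through $y$ that have more than $D$ points in $A'$. Suppose that all these spans have dimension at least $R$. Project generically to $\overline\F{}^R$, and take a nonzero polynomial of least degree vanishing on the image of $A'$. Its degree is at most $D$, so it vanishes on the images of these lines. Hence its gradient vanishes on the image of $A'$, and so vanishes identically. The polynomial is then a $p$th power, where $p={\rm char}\,\F$, contrary to minimality.

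So we can remove the points of $A$ one at a time, each having such a span $E(y)$ of dimension less than $R$ when it is removed. On any line, only the last $D$ points removed can fail to have its direction in $E(y)$. The inequality follows.
\end{proof}

For the rest of this section fix a thin set $X$, with a representative vector for each point. Fix also a set $\cU\subseteq\F^d$ of $N=Q^\kappa$ vectors, any $d$ of which are independent, where $1/5\le\kappa\le1/4$. A \emph{cell} is a matrix $\xi=u\otimes v$ with $u\in\cU$ and $v=zx$, where $x\in X$ and $z\in\F^*$. We call $u$ its \emph{row}, $v$ its \emph{vector} and $x$ its \emph{point}.

\begin{lem}\label{lem:full}
Let $S\subseteq\cU$ with $|S|\le d/2$, and let $E\subseteq\F^d\otimes\F^j$ be a subspace of dimension $O(w/\lambda)$. Put $E'=E+\langle S\rangle\otimes\F^j$, and call $u\in\cU\setminus S$ \emph{full} if $u\otimes\F^j\subseteq E'$. At most $(\dim E)/j$ rows are full. If $u\notin S$ is not full, then at most $Q^{o(1)}$ points $x\in X$ satisfy $u\otimes x\in E'$.
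\end{lem}
\begin{proof}
Any $m\le d/2$ full rows are independent modulo $\langle S\rangle$, which forces $mj\le\dim E=o(dj)$. A proper subspace of $\F^j$ contains at most $jQ^{3\delta}$ points of $X$.
\end{proof}

When no $S$ is mentioned, $S=\emptyset$. We now show that sums of cells cannot be too concentrated.

\begin{lem}\label{lem:expand}
Let $w/3\le h\le w$, and let $\Sigma$ be a set of at most $Q^{2h+21d}$ matrices. Then fewer than $N^hQ^{2h-21d}$ sequences of $h$ cells with distinct rows have their sum in $\Sigma$.
\end{lem}
\begin{proof}
Suppose not. Let $\xi_1,\dots,\xi_h$ be uniform among these sequences; its law is invariant under permutations. Write $\xi_i=z_iu_i\otimes x_i$ and $y_i=\xi_1+\dots+\xi_i$, and put
\[\varepsilon_i=\kappa+2+\delta-H(\xi_i\mid\xi_1,\dots,\xi_{i-1}).\]
The $\varepsilon_i$ are nonnegative and nondecreasing, and their sum is $O(d)$. Hence $\varepsilon_i=O(\lambda)$ for $i\le h/2$. Given the earlier cells, the successive conditional entropies of $u_i,x_i,z_i$ are within $\varepsilon_i$ of $\kappa,1+\delta,1$.

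\emph{Step 1: the row and the sum nearly determine the cell.}
There are at most $Q^{3i}$ sums of $i$ cells. Apply Lemma \ref{lem:joints} to them with $D=\lceil Q^{1/2}\rceil$ and $R=8i$. Let $\ell=y_i+\F\xi_i$. Then $H(y_i\mid\ell)\ge H(z_i\mid u_i,x_i,y_{i-1})\ge1-\varepsilon_i$, so
\begin{equation}\label{eq:E}
\dim E(y_i)<8i,\qquad \Pr(\xi_i\notin E(y_i))=O(\varepsilon_i+\lambda).
\end{equation}
At most $8i/j$ rows are full for $E(y_i)$. The rows $u_1,\dots,u_i$ are distinct, so by symmetry $u_i$ is full with probability at most $8/j$. Lemma \ref{lem:full} gives $H(x_i\mid u_i,y_i)=O(\varepsilon_i+\lambda)$.

Next apply Lemma \ref{lem:joints} to the sums of $i-1$ cells, with $D=\lceil Q^\lambda\rceil$ and $R=4w/\lambda$. Call the resulting subspaces $E^*(y)$. By Lemma \ref{lem:full}, at most $Q^{1+o(1)}$ pairs $(u,x)$ have $u\otimes x\in E^*(y_{i-1})$. On the other hand, $H(u_i,x_i\mid y_{i-1})\ge\kappa+1-\varepsilon_i$. So $\xi_i\in E^*(y_{i-1})$ with probability $O(\varepsilon_i+\lambda)$. Since $y_{i-1}\in\ell$, we get $H(z_i\mid u_i,x_i,y_i)\le H(y_{i-1}\mid\ell)=O(\varepsilon_i+\lambda)$. Altogether,
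\begin{equation}\label{eq:det}
H(\xi_i\mid u_i,y_i)=O(\varepsilon_i+\lambda).
\end{equation}

\emph{Step 2: choice of a scale.}
Let $\sigma_i=H(y_i)-H(y_{i-1})$. We have $I(\xi_i;y_i)=H(y_i)-H(y_{i-1}\mid\xi_i)\le\sigma_i+\varepsilon_i$. By \eqref{eq:det}, also $I(\xi_i;y_i)\ge2-O(\varepsilon_i+\lambda)$. Thus $\sigma_i\ge2-O(\varepsilon_i+\lambda)$. Since $\sum_i\sigma_i\le2h+21d$, it follows that $\sum_i\max(\sigma_i-2,0)=O(d)$.

Put $r=\lfloor d/720\rfloor$ and $\theta=10^{-4}$. By the pigeonhole principle there is a power $\nu$ of $3$, bounded by an absolute constant, such that
\begin{equation}\label{eq:scale}
\sum_{\nu r<i\le3\nu r}\max(\sigma_i-2,0)\le\theta r.
\end{equation}
As $\lambda$ is small, $3\nu r\le h/2$. Split the first $3\nu r$ cells into blocks $\Xi=(\Xi_1,\dots,\Xi_{3\nu})$ of $r$ cells. The mutual information between disjoint sets of blocks is $O(\lambda r)$. Below, $\lesssim$ and $\gtrsim$ allow an error $O(\lambda r)$.

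\emph{Step 3: resampling.}
Let $2\nu<b\le3\nu$ and $\Lambda=(\Xi_{b+1},\dots,\Xi_{3\nu})$. To form a \emph{copy at stage $b$}, resample the first $br$ cells from their conditional law given $(y_{br},\Lambda)$, and keep the first $\nu r$ of the new cells. Take $120$ copies at each of the $\nu$ stages, all conditionally independent given $\Xi$. The resampled cells followed by $\Lambda$ have the law of $\Xi$ and the same total $y_{3\nu r}$. By \eqref{eq:E} and symmetry, each kept cell lies in $E(y_{3\nu r})$ with probability $1-O(\lambda)$. Hence
\begin{equation}\label{eq:upper}
\text{the span of all kept cells has expected dimension at most }25\nu r.
\end{equation}

Let $\xi'$ be a copy at stage $b$, with rows $u'$ and points $x'$. By \eqref{eq:scale},
\[I(\xi';\Xi)=I(\xi_1,\dots,\xi_{\nu r};\,y_{br},\Lambda)\lesssim H(y_{br})-H(y_{(b-\nu)r})\le(2\nu+\theta)r.\]
Also $H(\xi'\mid u')\gtrsim2\nu r$, while $H(\xi'\mid u',\Xi)\lesssim0$ by \eqref{eq:det} and symmetry. Therefore
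\begin{equation}\label{eq:rows}
I(u';\Xi)\lesssim\theta r,\qquad I(u',x';\Xi\mid\Lambda)\gtrsim\nu r.
\end{equation}
Expand the second quantity over the blocks $a=1,\dots,b$. Its $a$th term is
\[H(\Xi_a\mid\Xi_{<a},\Lambda)-H(\Xi_a\mid\Xi_{<a},\Lambda,u',x').\]
The first entropy is constant in $a$ up to $O(\lambda r)$, and the second is nonincreasing by symmetry. So the last term is $\gtrsim\nu r/b\ge r/3$. Writing $\Xi_{-b}$ for all blocks except $\Xi_b$, we obtain
\[H(x'\mid u',\Xi_{-b})\gtrsim(1/3-\theta)r.\]

Let $\cK$ consist of $\Xi_{-b}$, all copies at earlier stages, and the rows of all copies at stage $b$. By conditional independence given $\Xi$, conditioning on the additional items $G$ of $\cK$ lowers the last entropy by at most $\sum_GI(\Xi_b;G\mid\Xi_{-b})$. For the rows of another copy at stage $b$, the summand is $\lesssim\theta r$ by \eqref{eq:rows}. For a copy $G$ at a stage $a<b$, it is at most
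\[I(\Xi_{>a};G\mid\Xi_{\le a})\le I(\Xi_{>a};G\mid y_{ar})\le I(\Xi_{>a};\Xi_{\le a})\lesssim0.\]
Consequently
\begin{equation}\label{eq:fresh}
H(x'\mid\cK)\gtrsim(1/3-120\theta)r.
\end{equation}
Call a row of $u'$ \emph{repeated} if it occurs in another copy at stage $b$. Given the other copies, $u'$ has entropy $\gtrsim\kappa\nu r-\theta r$ by \eqref{eq:rows}, and each repeated row saves $\kappa-o(1)$. So the expected number of repeated rows in $u'$ is $\lesssim5\theta r$.

\emph{Step 4: growth of the span.}
Let $E_0$ be the span of the kept cells from the stages before $b$. It is determined by $\cK$ and has dimension $O(d)$. Go through the kept cells at stage $b$, starting with $S=\emptyset$. Whenever a cell is outside $E_0+\langle S\rangle\otimes\F^j$, \emph{select} it and add its row to $S$. Stop if $|S|$ reaches $360r\le d/2$. The selected cells are independent modulo $E_0$. Let $\rho$ be their number.

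We describe the points of each copy given $\cK$, in terms of $\rho$. The pattern of selections costs entropy $o(r)$. Suppose first that the process does not stop. A point that is selected, or whose row is repeated, costs at most $1+\delta$. So does a point whose row is full for $E_0$ and the final $S$, and there are $o(r)$ of these. By Lemma \ref{lem:full}, every other point costs $o(1)$. If the process stops, we describe $\Xi_b$ instead, at a cost of at most $3r=\rho/120$ per copy, and use $H(x'\mid u',\Xi)\lesssim0$. Summing \eqref{eq:fresh} over the $120$ copies gives
\[120(1/3-120\theta)r\lesssim(1+\delta)\,\mathbb E\rho+600\theta r.\]
Hence $\mathbb E\rho\ge30r$. The $\nu$ stages together give expected dimension at least $30\nu r$, contrary to \eqref{eq:upper}.
\end{proof}

A \emph{relation} is a sequence of $w$ cells with distinct rows that solves the system
\[u_1\otimes v_1+\dots+u_w\otimes v_w=0.\]
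Its \emph{corank} is $w$ minus the dimension of the span of its cells.

\begin{thm}\label{thm:count}
At most $N^wQ^{w-3d}$ relations have corank at most $4d$.
\end{thm}
\begin{proof}
Suppose that the set $\Omega$ of these relations is larger, and give it the uniform law. In a relation $\omega$, call the point $x_i$ (or the vector $v_i$) \emph{free over $S$} if its value has conditional probability at most $Q^{-\lambda}$, given all the rows and $(v_l)_{l\in S}$. Let $I(\omega)$ be the set of $i$ such that $x_i$ is free over $[1,i-1]$ and $v_i$ is free over $[i+1,w]$. Put $m=16\lambda^{-3}$. We first claim that
\begin{equation}\label{eq:walk}
\Pr(|I(\omega)|\ge d)\le Q^{-2w/m+o(w)}.
\end{equation}

Condition on the rows. If $|I(\omega)|\ge d$, some interval $R$ of length $d$ contains a set $J\subseteq I(\omega)$ of size at least $\lambda d$. Fix $R$, $J$, and for each $i\in J$ one of the arcs covering $X$; there are $Q^{o(w)}$ choices. Let $\Omega'$ be the event that $J\subseteq I(\omega)$ and each $x_i$, $i\in J$, lies on its arc. Let $\chi$ be multiplication by the indicator of $\Omega'$. Let $\Pi_-$ and $\Pi_+$ be the conditional expectations given the vectors before $R$ and after $R$. Then
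\[\Pr(\Omega')^{2m}\le\|\Pi_-\chi\Pi_+\|^{2m}\le{\rm tr}\,(\Pi_-\chi\Pi_+\chi)^m.\]
The trace is the total weight of the closed walks $\omega_1,\dots,\omega_{2m}$ in $\Omega'$ whose steps alternately keep the part before $R$ and the part after $R$. The weight of a walk is the product of its transition probabilities.

On such a walk, the alternating sum of the parts before $R$ is zero, as is that of the parts after $R$. The rows in $R$ are independent, so $\sum_l(-1)^lv_i(\omega_l)=0$ for each $i\in J$. The points involved lie on one arc and $2m\le j$. Hence the terms belonging to each point cancel separately. In particular, each point occurs at least twice.

Fix, for every $i\in J$, the pattern of equalities among the $x_i(\omega_l)$; there are $Q^{o(w)}$ possibilities. At the last occurrence of a point, the vector is prescribed by the earlier terms. Consider the $m$ steps that keep the part before $R$. If at least half of them repeat an earlier point at index $i$, these points are prescribed. Otherwise more than $m/2$ distinct points occur, and so more than $m/2$ vectors are prescribed.

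Reveal the new vectors in increasing order in the steps that keep the part before $R$, and in decreasing order in the other steps. By the definition of $I$, each prescribed value contributes a factor at most $Q^{-\lambda}$. There are at most $Q^{3w}$ choices of $\omega_1$, and we bound the closing transition by $1$. So the trace is at most $Q^{3w+o(w)-\lambda|J|m/2}\le Q^{-4w}$. This proves \eqref{eq:walk}.

Every relation can be reordered greedily so that, for some $h$, each $x_i$ with $i\le h$ is free over $[1,i-1]$, and no $x_i$ with $i>h$ is free over $[1,h]$. The set $\Omega$ is invariant under reordering. By \eqref{eq:walk}, there is therefore a set $\Omega''$ of at least $N^wQ^{w-4d}$ relations that have this property with the same $h$ and satisfy $|I(\omega)|<d$.

Given the rows and $v_1,\dots,v_h$, a member of $\Omega''$ has at most $Q^{\lambda w}=Q^d$ possibilities for its remaining points. It then has at most $Q^{4d}$ possibilities for its scalars, by the bound on the corank. So $(u_1,\dots,u_w,v_1,\dots,v_h)$ takes at least $N^wQ^{w-9d}$ values on $\Omega''$, and $h\ge w/2-5d$.

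Given the rows and $v_{h+1},\dots,v_w$, reveal $v_h,\dots,v_1$ in turn. Fewer than $d$ of these are free over the later indices. Hence there are at most $Q^{d+2d+o(w)}\le Q^{4d}$ possibilities, and $h\le w/2+5d$.

Now choose $u_{h+1},\dots,u_w$ for which the first $h$ cells take at least $N^hQ^{w-9d}\ge N^hQ^{2h-21d}$ values. Their sum is determined by $v_{h+1},\dots,v_w$, so it takes at most $Q^{(2+\delta)(w-h)}\le Q^{2h+21d}$ values. This contradicts Lemma \ref{lem:expand}.
\end{proof}

\section{Long MDS codes and curves}
Let $C$ be an $[n,k]$ MDS code over $\F$. For a set $T$ of fewer than $k$ coordinates, let $C_T$ be the subcode vanishing on $T$. We call $\dim C_T=k-|T|$ the \emph{level} of $T$. The columns of $C_T$ outside $T$ form an arc, the projection from $T$ of the arc of $C$. We identify a coordinate with its point on this arc. Products of vectors are taken coordinatewise.

Until Theorem \ref{thm:curve} we assume
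\begin{equation}\label{eq:range}
n\ge Q^{1-\delta},\qquad Q^{1/5}\le k\le3Q^{1/5}.
\end{equation}
Put $t=w-d-j$.

\begin{lem}\label{lem:mult}
Let $T$ be a random set of level $j$, and let $B$ be a random $t$-subset of $T$. With probability at least $1-Q^{-\lambda d/6}$, there are a set $S$ disjoint from $T$, omitting at most $3Q^{-\delta}n$ coordinates, and a nonconstant $z\in\F^S$, such that $zC_T\subseteq C_{T\setminus B}$ on $S$.
\end{lem}
\begin{proof}
For each $T$ of level $j$, fix a basis of $C_T$ and let $v_T(i)\in\F^j$ be the columns. Fix a thin set $X_T$ from Lemma \ref{lem:cont} that contains all but $Q^{-\delta}n$ of their points. Put $T_0=T\setminus B$.

\emph{Step 1: the corank is large.}
Let $W$ be a random sequence of $w$ distinct coordinates outside $T$. The code $C_{T_0}|_W$ has a $[w,d]$ MDS dual. Its columns $u_i$ satisfy $\sum_{i\in W}u_i\otimes v_T(i)=0$. We claim that
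\begin{equation}\label{eq:corank}
\Pr(\text{all the points lie in $X_T$ and the corank is at most }4d)\le Q^{-d}.
\end{equation}
Condition on the set $T_0\cup W$, which has $N=k+d$ elements. The $u_i$ can be taken from the columns $\cU$ of the dual of $C|_{T_0\cup W}$. There are at least $N^wQ^{w-d-o(w)}$ choices of $(W,B)$. They give distinct relations, because $C_T|_W$ determines $C_T$ inside $C_{T_0}$. Theorem \ref{thm:count}, applied to each of the $Q^{o(w)}$ thin sets, gives \eqref{eq:corank}.

\emph{Step 2: many $B$ give the same points.}
Let ${\bf i}=(i_1,\dots,i_{2w})$ be a random sequence of distinct coordinates outside $T$, with points $x_1,\dots,x_{2w}$. A \emph{companion} of $B$ is a $t$-set $B'$, disjoint from $T_0$ and ${\bf i}$, such that $T_0\cup B'$ gives the same thin set and the same points on ${\bf i}$. We claim that
\begin{equation}\label{eq:comp}
\Pr(\text{all $x_l\in X_T$ and $B$ has fewer than $Q^{d/2}$ companions})\le Q^{-\lambda d/5}.
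\end{equation}
Call $l$ \emph{fresh} if the value of $x_l$ has conditional probability at most $Q^{-\lambda/2}$, given $T_0$, ${\bf i}$, $X_T$ and $x_1,\dots,x_{l-1}$. Consider only outcomes with all $x_l\in X_T$.

For fixed $T_0$ and ${\bf i}$, the outcomes with fewer than $w-3d$ fresh indices give at most $Q^{w-3d+\lambda w+o(w)}$ values of $(X_T,x_1,\dots,x_{2w})$. There are at least $Q^{w-d-o(w)}$ sets $B$. So these outcomes contribute at most $Q^{-d/2+o(w)}$ to \eqref{eq:comp}.

Otherwise, some $w$-subsequence $W$ contains $w-3d$ fresh indices. By \eqref{eq:corank} and a union bound we may assume that its corank exceeds $4d$. Then more than $d$ fresh indices of $W$ have their cell in the span of the earlier cells of $W$. At most $w/j$ of their rows are full. By Lemma \ref{lem:full}, at least $d/2$ fresh points therefore lie in sets of size $Q^{o(1)}$ determined by $T_0$, $W$, $X_T$ and the earlier points. A union bound over $W$ and these indices shows that this has probability at most $Q^{-\lambda d/4+o(w)}$. This proves \eqref{eq:comp}.

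\emph{Step 3: extension to most coordinates.}
For $S$ disjoint from $T$, let
\[Z(S)=\{z\in\F^S:\ zC_T\subseteq C_{T_0}\text{ on }S\}.\]
If $|S|=t+j$, this space has dimension $t+j<w$. If $|S|\ge t+j$, the codewords $zf$, $f\in C_T$, are determined by their values on $S$. Hence restriction $Z(S\cup\{i\})\to Z(S)$ is injective. Say that $i$ \emph{cuts} $S$ if it is not surjective. Every element of $Z(S)$ extends to all the non-cutting coordinates simultaneously.

Now choose ${\bf i}$ adaptively. Choose $i_l$ uniformly among the unused coordinates whose point lies in $X_T$. However, if $l>t+j$ and at least $Q^{-\delta}n$ of these cut $\{i_1,\dots,i_{l-1}\}$, choose uniformly among those that cut. This law has density at most $Q^{2\delta w}$ with respect to the uniform one. By \eqref{eq:comp}, $B$ has at least $Q^{d/2}$ companions with probability at least $1-Q^{-\lambda d/6}$.

Each companion $B'$ gives $z\in Z({\bf i})$ with $zC_T=C_{T_0\cup B'}$ on ${\bf i}$, and $z$ determines $B'$. So $\dim Z({\bf i})\ge2$. Fewer than $w$ cuts are possible. Hence at some step $l>t+j$, fewer than $Q^{-\delta}n$ of the available coordinates cut. Extending a nonconstant element of $Z$ from that step proves the lemma.
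\end{proof}

Put $a=\lceil\log_2Q\rceil+3$, $M=w^3$, $\Delta=4M^2$ and $\alpha=Q^{-\delta/2}$. Note that $\alpha\Delta^4\to0$. We use B\'ezout's bound that distinct irreducible curves of degrees $e,e'$ have at most $ee'$ common points. We also use that a reduced curve of degree $e$ has at most $e^2$ singular points.

Call a set $T$ of level $a$ \emph{good} if all but $\alpha n$ coordinates lie on a reduced curve $\cY_T\subseteq\PP^{a-1}$ of degree at most $\Delta$, whose geometric components are nondegenerate and defined over $\F$.

\begin{lem}\label{lem:good}
A random set of level $a$ is good with probability at least $1-Q^{-10}$.
\end{lem}
\begin{proof}
Choose at random an $M$-subset $B^*$ of $T$ and a set $T''\supseteq T$ of level $1$. Let $f_0$ span $C_{T''}$. Cover $T''\setminus T$ at random by at most $a$ sets of size $j-1$. Their complements $T_l$ in $T''$ have level $j$, and the codes $C_{T_l}$ contain $f_0$ and span $C_T$. With probability at least $1-aM^tQ^{-\lambda d/6}\ge1-Q^{-10}$, the conclusion of Lemma \ref{lem:mult} holds for every $T_l$ and every $t$-subset $B$ of $B^*$. Assume this, and put $L=C_{T\setminus B^*}$.

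Fix $l$, and let $z$ belong to $(T_l,B)$. Only constants multiply a nontrivial MDS code into itself. So some codeword $zf$, $f\in C_{T_l}$, is nonzero at some coordinate of $B$, which we call a pivot. Repeat with sets $B$ that avoid all earlier pivots. This gives $M-t$ functions $z$ with $zC_{T_l}\subseteq L$, which are linearly independent by triangularity.

Do this for every $l$, and let $S$ be the common domain of all these functions, with $T''$ removed. From now on we restrict to $S$, which omits at most $4aMQ^{-\delta}n$ coordinates. For each $l$, the words $zf_0$ span a subspace of $L$ of codimension at most $t+a$. The intersection $L_0$ of these subspaces has codimension $\gamma\le a(t+a)$, and
\[(f/f_0)L_0\subseteq L\qquad\text{for all }f\in C_T.\]

Take a basis $f_0,\dots,f_{a-1}$ of $C_T$ and put $x_i=f_i/f_0$. Let $y_1=\sum_{i\ge1}p_ix_i$ and $y_2=\sum_{i\ge1}p'_ix_i$, with indeterminates $p_i,p_i'$, and extend scalars to $K=\F(p,p')$. Since $\gamma^2<M$, there is $g\ne0$ with $gy_2^b\in L$ for $0\le b\le\gamma$. Let $e=\dim L$. The space $L+y_1L+\dots+y_1^eL$ has dimension at most $e+e\gamma$. So its $(e+1)(\gamma+1)$ elements $gy_1^cy_2^b$ are dependent. Hence a nonzero polynomial $P$ over $K$, of degree at most $2M$, satisfies $P(y_1,y_2)=0$ wherever $g\ne0$.

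Choose such a $P$ of least degree. It also has least degree over $\overline K$, so it is squarefree there. Differentiating with respect to the indeterminates gives
\[x_i\,\partial_1P+\partial_{p_i}P=0,\qquad x_i\,\partial_2P+\partial_{p'_i}P=0\]
at the same coordinates. On each component of $P=0$, one of $\partial_1P,\partial_2P$ is not identically zero, and these equations define a rational map to $\PP^{a-1}$ given by forms of degree at most $2M$. The images have total degree at most $\Delta$, and they contain all but $\Delta$ of these coordinates. Discard the images that contain at most $\Delta^2$ coordinates. The remaining ones are nondegenerate curves, since they contain $a$ points of an arc. They are defined over $\F$ by B\'ezout's bound. At most $\alpha n$ coordinates have been lost.
\end{proof}

Let $\pi_s$ denote projection from $s$. For good $T$, call a coordinate $s\notin T$ \emph{special} if it is a singular point of $\cY_T$, or if $\pi_s$ does not map $\cY_T$ birationally onto its image.

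\begin{lem}\label{lem:special}
At most $\Delta^3$ coordinates are special. If $x\notin\cY_T$ is not special, then at most $\Delta^3$ smooth points $s$ of $\cY_T$ satisfy $\pi_s(x)\in\pi_s(\cY_T)$.
\end{lem}
\begin{proof}
If $\pi_s$ is inseparable on a component, all tangent lines of that component pass through $s$. This happens for at most one $s$ per component. If $\pi_s$ is not generically injective, there are components $Y,Y'$, possibly equal, such that the line from $s$ to a generic point of either contains a different, generic, point of the other.

Suppose that $m=a-3$ coordinates $s_1,\dots,s_m$ have this property for the same $Y,Y'$. Start from a generic $y\in Y$. For each $I\subseteq[m]$, move to the other point along the directions $s_i$, $i\in I$, in turn. We reach a point $y+\sum_{i\in I}c_is_i$ with all $c_i\ne0$. These $2^m>\Delta$ points of $\cY_T$ are distinct and lie in a hyperplane, which is impossible. So at most $\Delta^2+\Delta+m\Delta^2$ coordinates are special.

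In the second statement, the line $sx$ is tangent at $s$ or meets $\cY_T$ again. Hence $\pi_x(s)$ is a singular point of $\pi_x(\cY_T)$. There are at most $\Delta^2$ such points, each with at most $\Delta$ preimages.
\end{proof}

\begin{lem}\label{lem:most}
Under \eqref{eq:range}, at least $0.9n$ columns of $C$ lie on an absolutely irreducible curve over $\F$ of degree at most $k+\Delta$.
\end{lem}
\begin{proof}
Choose $T$ of level $a-1$ at random, and write $\cY_s=\cY_{T\setminus\{s\}}$. Given $T\setminus\{s\}$, the coordinate $s$ is uniform among at least $n/2$ choices. By Lemmas \ref{lem:good} and \ref{lem:special} and Markov's inequality, we can fix $T$ with the following properties.
\begin{itemize}
\item[(a)] For every $s\in T$, the set $T\setminus\{s\}$ is good and $s$ is not special for it.
\item[(b)] At most $10k\Delta^3$ pairs $(s,x)$ satisfy $s\in\cY_s$, $x\notin\cY_s$ and $\pi_s(x)\in\pi_s(\cY_s)$.
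\end{itemize}
Fix $s_0\in T$, and let $Y$ be a component of $\pi_{s_0}(\cY_{s_0})$ that contains at least $n/\Delta^2$ coordinates. By B\'ezout's bound and (a), for each $s\in T$ the curve $Y$ is the birational image of a unique component $Y_s$ of $\cY_s$.

Choose $0\ne f_0\in C_T$ and $f_s\in C_{T\setminus\{s\}}\setminus C_T$. Let $D$ be the divisor cut by $f_0$ on the normalization of $Y$. The function $f_s/f_0$ on $Y_s$ gives a function $g_s$ on $Y$. It lies in the Riemann--Roch space $\cL(D)$ if $s\notin Y_s$, and in $\cL(D+P_s)$ for a single place $P_s$ if $s\in Y_s$. For a coordinate $x$ on $Y$ we have
\begin{equation}\label{eq:agree}
f_s(x)=g_s(x)f_0(x),
\end{equation}
provided that $f_0(x)\ne0$, that $x\in\cY_s$, and that $x$ is a smooth point of $\pi_s(\cY_s)$.

At most $\Delta+1$ elements $s\in T$ satisfy $s\notin Y_s$. Otherwise $\Delta+2$ of the $g_s$ would be linearly dependent. By \eqref{eq:agree}, a nonzero codeword would then have at least $n/\Delta^2-k-(\Delta+2)(\alpha n+\Delta^2)\ge k$ zeros. A smooth point $s$ lies on only one component of $\cY_s$, and $|T|>2\Delta+2$. So there is only one such component $Y$, and it contains at least $0.99n$ coordinates.

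Map $Y$ to $\PP^{k-1}$ by $C_T/f_0$ and all the $g_s$. The image has degree at most $\Delta+|T|$. It contains each coordinate on $Y$ that meets the conditions of \eqref{eq:agree} for every $s$. By (b), this excludes at most $k+k\Delta^2+(\Delta+1)\alpha n+10k\Delta^3<0.09n$ coordinates.
\end{proof}

We now remove the restriction on $k$ and account for nearly all columns.

\begin{thm}\label{thm:curve}
Let $n\ge Q^{1-\delta/2}$ and $Q^{1/4}\le k\le n/2$. Then all but $16\Delta$ columns of $C$ lie on an absolutely irreducible curve over $\F$ of degree at most $k+\Delta$. Since $\Delta=Q^{6\beta}\cdot O(1)$, Theorem \ref{thm:main}(i) holds with $\delta_0=\delta/2$.
\end{thm}
\begin{proof}
Let $T$ have level $b\in[Q^{1/5},3Q^{1/5}]$. Lemma \ref{lem:most} applies to $C_T$ with the coordinates in $T$ deleted. It gives a nondegenerate curve $Y_T$ with
\[b-1\le\deg Y_T\le b+\Delta.\]
By B\'ezout's bound, if $T'\supseteq T$ also has level in this range, projection maps $Y_T$ onto $Y_{T'}$. If $|T'\setminus T|\le6\Delta$, this map is birational, because $\deg Y_T<2\deg Y_{T'}$. The degree then drops by the degree of the base divisor of $C_{T'}$ on the normalization of $Y_T$.

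We claim that for $b\ge2Q^{1/5}$, fewer than $6\Delta$ coordinates outside $T$ are off $Y_T$. Suppose that $E$ is a set of $6\Delta$ such coordinates. For $E'\subseteq E$, let $D(E')$ be the base divisor of $C_{T\cup E'}$. Its degree is within $\Delta+1$ of $|E'|$, and $D(E')\le D(E)$. Each place of $D(E)$ maps to a point in the span of $E$ that is not in $E$. Expressing this point needs at least two elements of $E$. So for a uniformly random subset $E'$, the place occurs in $D(E')$ with probability at most $1/4$. Taking expectations gives $3\Delta-\Delta-1\le(7\Delta+1)/4$, which is false. This proves the claim.

Now take $b=\lceil2Q^{1/5}\rceil$, and choose $T$ of level $b$ with $\deg Y_T$ maximal. Let $s\in T$. Projecting $Y_{T\setminus\{s\}}$ from a coordinate on it lowers its degree and gives a curve of level $b$. Hence $\deg Y_{T\setminus\{s\}}\le\deg Y_T+1$. Define $f_0,f_s,D,g_s$ as in the preceding proof, now with $Y=Y_T$ and $Y_s=Y_{T\setminus\{s\}}$. Either $g_s\in\cL(D)$, or $g_s\in\cL(D+P_s)\setminus\cL(D)$ for a single place $P_s$. Let $Y^*\subseteq\PP^{k-1}$ be the image of $Y_T$ under $C_T/f_0$ and all the $g_s$. Its degree is at most $\deg Y_T$ plus the number of distinct $P_s$, and so at most $k+\Delta$.

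It remains to count the columns off $Y^*$. Fewer than $6\Delta$ coordinates outside $T$ are off $Y_T$. At most $\Delta+1$ are singular points of $Y_T$. Indeed, projection from $\Delta+2$ singular points would give a nondegenerate curve in $\PP^{b-\Delta-3}$ of degree at most $b-\Delta-4$.

If a coordinate is a smooth point of $Y_T$ and lies on every $Y_{T\setminus\{s\}}$, then it lies on $Y^*$. Suppose that $6\Delta$ smooth points are off $Y^*$. Choose for each an $s$ such that it is off $Y_{T\setminus\{s\}}$, and let $S$ be the set of these $s$. All $6\Delta$ points are then off $Y_{T\setminus S}$, contrary to the claim.

In particular $Y^*$ is nondegenerate, so $\deg Y^*\ge k-1$. There are therefore at least $|T|-\Delta-1$ distinct places $P_s$. Hence all but $2\Delta+2$ elements $s\in T$ have a place $P_s$ that is not shared with another element. Such a place maps to the point where only $f_s$ is nonzero, which is column $s$. In total at most $16\Delta$ columns are off $Y^*$.
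\end{proof}

\section{Quantum codes}
We recall the Hermitian construction.

\begin{lem}[\cite{AK,KKKS}]\label{lem:herm}
If an $[n,k]$ MDS code over $\F_{q^2}$ satisfies $\sum_if_ig_i^q=0$ for all codewords $f,g$, then there is an $[[n,n-2k,k+1]]_q$ quantum MDS code.
\end{lem}

Quantum MDS codes are pure \cite{KKKS}. So every quantum MDS code with an $\F_{q^2}$-linear stabilizer arises in this way. The next theorem bounds the distance of all these codes.

\begin{thm}\label{thm:herm}
Let $\epsilon>0$ and let $q$ be sufficiently large. A Hermitian self-orthogonal $[n,k]$ MDS code $C$ over $\F_{q^2}$ with $n\ge q^{2-2\delta_0}$ has $k\le q^{1+\epsilon}$.
\end{thm}
\begin{proof}
We may assume $\epsilon<1$. Suppose that $k>q^{1+\epsilon}$. Put $Q=q^2$ and $\Delta=\lceil q^{\epsilon/4}\rceil$. Since $k\le n/2$, Theorem \ref{thm:main}(i) gives a curve $Y$ of degree at most $k+\Delta$ that contains all but $\Delta$ columns. As above, at most $\Delta+1$ columns are singular points of $Y$. Call the columns that are smooth points of $Y$ \emph{regular}.

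The code $C$ is a subspace of codimension at most $\Delta+1$ in the space of sections of $\mathcal O(1)$ on the normalization of $Y$. Projection from $k-2$ regular columns gives a nonconstant function $z$ on $Y$, defined over $\F_Q$, of degree at most $\Delta+2$.

Let $V$ be the space of those $f\in C$ that vanish on $q$ times the pole divisor of $z$ and for which, for $0\le i<q$, the section $z^if$ belongs to $C$ and vanishes at the columns that are not regular. Its codimension in $C$ is at most
\[q(\Delta+2)+q(\Delta+1)+q(2\Delta+1)=4q(\Delta+1).\]
For $f\in V$ and $0\le i,l<q$, orthogonality of $z^if$ and $z^lf$ gives
\[\sum_xz(x)^{i+ql}f_x^{q+1}=0,\]
where $x$ runs over the regular columns with $z(x)\ne\infty$. The exponents $i+ql$ run through $0,\dots,Q-1$. Hence $\sum_{z(x)=\zeta}f_x^{q+1}=0$ for every $\zeta\in\F_Q$. So the restriction of $V$ to a nonempty fibre of $z$ is never surjective.

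Each fibre has at most $\Delta+2$ regular columns. Choose $\lfloor k/(\Delta+2)\rfloor$ nonempty fibres over $\F_Q$. Their union has at most $k$ columns, so $C$ restricts onto it. Therefore $V$ has codimension at least $\lfloor k/(\Delta+2)\rfloor$. This gives $k=O(q\Delta^2)=O(q^{1+\epsilon/2})$, a contradiction.
\end{proof}

\begin{rem}{\rm
The distance $q+1$ attained in \cite{JX} at length $q^2+1$ is thus optimal up to a factor $q^{o(1)}$, among all codes from the Hermitian construction of length at least $q^{2-2\delta_0}$. For fixed characteristic and large $q$, the distances of order $q^2$ in \cite{McG} cannot be obtained from the Hermitian construction at any length. The case $n=2k$ shows that an absolutely maximally entangled state given by a Hermitian self-dual code has fewer than $q^{2-2\delta_0}$ parties.
}\end{rem}

\begin{rem}{\rm
The constant $\delta_0$ given by our proof is very small, and we have not computed it. For Hermitian self-dual MDS codes, the gap between the length $2q$ of \cite{HZ} and our bound remains open. The proof uses linearity over $\F_{q^2}$ throughout, and gives no bound for general stabilizer codes.
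}\end{rem}

\end{document}
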